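\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb R}
\newcommand{\calc}{\mathcal C}
\newcommand{\calh}{\mathcal H}
\newcommand{\sfp}{{\sf p}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ran}{\bbR_{\rm an,exp}}

\begin{document}

\title{Limit experiments and efficient estimation in closed-form models\\ without regularity conditions\footnote{2020 Mathematics Subject Classification: Primary 62F12, 62B15; Secondary 62F15, 03C64, 22E25.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\it Summary}\quad
This article shows that the limit theory of parametric estimation needs neither smoothness nor knowledge of the type of non-regularity, provided that the model is given by a formula. We consider independent observations whose density is proportional to a function definable in the structure $\Ran$. Jumps, cusps, poles and moving supports are allowed, in any dimension. Such a model has a self-similar limit experiment at every parameter value. Suppose that it is also identifiable, is continuous on a compact parameter set and satisfies a weak moment condition. Then, at almost every parameter value, the limit is a shift experiment on a nilpotent Lie group. The posterior mean has an exact rate, converges with all moments to the Pitman estimator of that experiment, and is locally asymptotically minimax. Credible intervals have asymptotically exact coverage. At the remaining points, including boundary points and points where identifiability fails, the posterior limit is obtained under conditions on local covering numbers and prior mass.

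The examples are (i) the generalized inverse Gaussian distribution at a boundary point with infinite Fisher information, (ii) overfitted Gaussian mixtures, and (iii) a family of models showing that every nilpotent Lie group with dilations occurs.

\section{Introduction}

The aim of this article is to prove that a parametric model given by a closed formula has an asymptotic estimation theory, whatever its non-regularity may be.

We start from the scheme of Ibragimov and Has'minskii \cite{IH}. One chooses matrices $a_n\to0$ and shows that the field
\[
Z_n(u)=dP^n_{\theta^*+a_nu}\big/dP^n_{\theta^*}
\]
converges to a field $Z$. Given suitable tail estimates, the normalized Bayes estimator converges to
\begin{equation}\label{pitman}
\int uZ(u)\,du\Big/\int Z(u)\,du .
\end{equation}
In a regular model $a_n=n^{-1/2}I$, the limit is a Gaussian shift, and one obtains the efficiency theory of H\'ajek \cite{Hajek} and Le Cam \cite{LeCam}. Yoshida and Yoshida \cite{YY} extended the scheme, for maximum likelihood type and penalized estimators, to boundary points. They replaced $\bbR^\sfp$ by a limit set $U$ of $a_n^{-1}(\Theta-\theta^*)$ that need not be a cone, and in \cite{YY2} they applied this to non-identifiable models.

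In these theorems the normalization, the set $U$ and the field $Z$ are inputs. For densities that are not smooth in the parameter, they have been found one class at a time. Jumps, cusps and poles with a scalar parameter are treated in \cite[Chapters V, VI]{IH}. Other discontinuous families are treated by Pflug \cite{Pflug} and by Ghosal, Ghosh and Samanta \cite{GGS}, unknown endpoints by Smith \cite{Smith}, and regression with a moving support or jump by Hirano and Porter \cite{HP} and Chernozhukov and Hong \cite{CH}. To our knowledge, no earlier result guarantees that a rate, a limit law or an efficient estimator exists when the form of the singularity is not specified.

We prove this for all densities built from polynomials, $\exp$, $\log$ and restricted analytic functions, with arbitrary finite case distinctions. Our main result, Theorem \ref{thmMain}, says that at almost every parameter value:
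\begin{itemize}
\item the local parameter space $U$ is a simply connected nilpotent Lie group with dilations, and the limit experiment is invariant under its translations;
\item the posterior mean of a real parameter of interest has an exact rate, and its limit is the analogue of (\ref{pitman}) with Haar measure;
\item this estimator is regular and locally asymptotically minimax;
\item posterior quantiles are asymptotically exact confidence bounds.
\end{itemize}
Local asymptotic normality is the case of a Gaussian experiment on the group $\bbR^\sfp$. The first statement cannot be sharpened by restricting the group, since every such group occurs. We work with Bayes estimators because, at this level of generality, the likelihood may be unbounded and have no maximizer.

The method is to use definable curves $n\mapsto\theta(n)$ as local parameters, in place of $\theta^*+a_nu$. Hellinger transforms cannot oscillate along such curves, so the limit experiment exists. Near a generic point, the local models at all base points look alike. This makes the limit homogeneous, and a homogeneous self-similar space is a nilpotent group. The idea that unique tangents are almost everywhere homogeneous comes from metric geometry; see Le Donne \cite{LeDonne}.

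Section 2 contains the theory that applies at a given parameter value. Section 3 states the main theorem and gives the examples that go with it. The proofs are in Sections 4 and 5. Section 6 proves a lemma on integrals that is used throughout.

\section{General theory}

\subsection{Settings}

A set or function is called \emph{definable} if it is definable, with real parameters, in $\Ran$. This means that it can be described by polynomials, $\exp$, $\log$ and restrictions of analytic functions to compact cubes, using composition, inequalities, Boolean operations and quantifiers. This structure is o-minimal \cite{DMM}. We use the monotonicity theorem, cell decomposition and definable choice \cite{vdD} freely.

The sample space is the product of $\bbR^\sfd$ and a finite set, and $\mu$ is the product of Lebesgue measure and counting measure. We observe independent $X_1,\dots,X_n$ with common law $P_\theta=p(\cdot,\theta)\mu$, where $\theta\in\Theta\subset\bbR^\sfp$. We estimate $\psi(\theta)$ using a prior probability $\pi$. The posterior is denoted by $\Pi_n$, and $\hat\psi_n=\int\psi\,d\Pi_n$.
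\begin{description}
\item[{[T]}] $\Theta$ is definable, and $p(x,\theta)=f(x,\theta)/\int f(\cdot,\theta)\,d\mu$ for a definable $f\ge0$. The prior has a definable Lebesgue density, and $\psi:\Theta\to\bbR$ is bounded and definable.
\end{description}
The normalizing constant need not be definable. For weights $\alpha_j\ge0$ with $\sum_{j=0}^k\alpha_j=1$, put
\[
D_\alpha(\theta_0,\dots,\theta_k)=1-\int\prod_{j:\alpha_j>0}p(x,\theta_j)^{\alpha_j}\mu(dx).
\]
Then $h=(2D_{(1/2,1/2)})^{1/2}$ is the Hellinger distance. We write $h_t=\sqrt t\,h$ and $B(\theta,\ep)=\{\theta'\in\Theta;\ h(\theta,\theta')<\ep\}$.

A function $g$ with values in $[0,\infty]$ is called \emph{almost definable} if for every $\ep>0$ there is a definable $g_\ep$ with $e^{-\ep}g_\ep\le g\le e^{\ep}g_\ep$. This property is preserved by powers, by suprema and infima over a variable, by composition with definable maps, and by division by an almost definable function with values in $(0,\infty)$. An almost definable function of one variable has one-sided limits in $[0,\infty]$, also at infinity.

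\begin{lemma}\label{lemInt}
If $g(y,x)\in[0,\infty]$ is definable, then $y\mapsto\int g(y,x)\,dx$ is almost definable.
\end{lemma}

For globally subanalytic $g$ the integral is even definable, by Comte, Lion and Rolin \cite{CLR}. That class excludes the exponential function, so we give a proof in Section 6. Under [T], the lemma shows that $D_\alpha$ and $h$ are almost definable. Indeed, with $f_j=f(\cdot,\theta_j)$, the inequality of arithmetic and geometric means gives
\[
D_\alpha=\inf_{c_0,\dots,c_k>0}
\frac{\int\{\sum_j\alpha_jc_jf_j-\prod_j(c_jf_j)^{\alpha_j}\}\,d\mu}{\int\sum_j\alpha_jc_jf_j\,d\mu},
\]
and both integrands are nonnegative and definable.

Fix a definable $\rho$ with $\rho\le h\le2\rho$, and put
\[
V(\theta,\ep)=\pi\{\theta';\ \rho(\theta,\theta')\le\ep\},\qquad
\omega(\theta,\ep)=\sup\{|\psi(\theta')-\psi(\theta)|;\ \rho(\theta,\theta')\le\ep\}.
\]
For a given $\theta^*\in\Theta$ our normalizations are
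\[
m_t=V(\theta^*,t^{-1/2}),\qquad r_t=\omega(\theta^*,t^{-1/2}),\qquad \psi_t=\frac{\psi-\psi(\theta^*)}{r_t}.
\]
Finally, let $\Theta_t(R)=\{\theta;\ h_t(\theta,\theta^*)<R\}$.

\subsection{Limit theorems}

Let $\calc$ be the set of definable curves $\gamma:(0,\infty)\to\Theta$ such that $h_t(\gamma(t),\theta^*)$ is bounded as $t\to\infty$.

\begin{theorem}\label{thmA}
Assume {\rm[T]}, and let $\theta^*$ be any point of $\Theta$. For curves in $\calc$, the limits
\[
d(\gamma,\gamma')=\lim_{t\to\infty}h_t\big(\gamma(t),\gamma'(t)\big),\qquad
H_\alpha(\gamma_0,\dots,\gamma_k)=\lim_{t\to\infty}e^{-tD_\alpha(\gamma_0(t),\dots,\gamma_k(t))}
\]
exist. Let $U$ be the completion of $\calc$ modulo $d=0$, and let $o\in U$ be the constant curve $\theta^*$. The $H_\alpha$ extend continuously to $U$ and are the Hellinger transforms of an experiment $(Q_u)_{u\in U}$. The experiments $(P^n_{\gamma(n)})_{\gamma\in\calc}$ converge weakly to $(Q_\gamma)_{\gamma\in\calc}$. The maps $(\sigma_c\gamma)(t)=\gamma(t/c)$, $c>0$, extend to $U$, fix $o$, multiply $d$ by $\sqrt c$, and satisfy
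\begin{equation}\label{selfsim}
H_\alpha(\sigma_cu_0,\dots,\sigma_cu_k)=H_\alpha(u_0,\dots,u_k)^c .
\end{equation}
\end{theorem}

By (\ref{selfsim}), observing $l$ independent copies of the limit experiment is equivalent to dilating its parameter by $\sigma_l$. We write $Z_u(v)$ for the density of the absolutely continuous part of $Q_v$ with respect to $Q_u$, regarded as a random variable under $Q_u$, and we put $Z=Z_o$. Consider the following conditions at $\theta^*$.
\begin{description}
\item[{[L1]}] For every $\delta>0$ there is $N$ such that each ball $B(\theta^*,\ep)$, $\ep>0$, can be covered by $N$ sets of $h$-diameter at most $\delta\ep$.
\item[{[L2]}] For some $K$ and all small $\ep$, $V(\theta^*,\ep)\ge\ep^K$ and $\omega(\theta^*,\ep)\ge\ep^K$.
\end{description}

\begin{theorem}\label{thmB}
Assume {\rm[T]}, {\rm[L1]} and {\rm[L2]}. Then closed balls in $U$ are compact, and $m_t$ and $r_t$ are regularly varying. There is a Radon measure $\nu$ on $U\times\bbR$ such that the following hold under $P^n_{\theta^*}$.
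\begin{description}
\item[(i)] $\displaystyle \frac1{m_n}\int\prod_{i=1}^n\frac{p(X_i,\theta)}{p(X_i,\theta^*)}\,\pi(d\theta)\overset{d}{\to}\int Z(u)\,\nu(du,dy)$, and the limit is a.s.\ positive and finite.
\item[(ii)] The posterior law of $\psi_n$ converges in distribution to the $y$-marginal of $Z(u)\nu(du,dy)/\int Z\,d\nu$.
\item[(iii)] With convergence of all moments,
\begin{equation}\label{xi}
\frac{\hat\psi_n-\psi(\theta^*)}{r_n}\overset{d}{\to}\xi=\frac{\int yZ(u)\,\nu(du,dy)}{\int Z(u)\,\nu(du,dy)}.
\end{equation}
\end{description}
\end{theorem}

\begin{remark}\label{remL}
Neither identifiability nor an interior point is assumed. Under the conditions of Section 3, [L1] and [L2] hold automatically at almost every point. They can fail at special points. For example, let $X$ be uniform on $[0,1]$ and $Y\sim N(a1_{\{X\le b\}},1)$, with $(a,b)\in[0,1]^2$ and $a^*=0$. The points $(2^j\ep,4^{-j})$, $1\le j\le\log_2(1/\ep)$, lie within $O(\ep)$ of $\theta^*$ and at mutual distances of order $\ep$. Hence [L1] fails.
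\end{remark}

\subsection{Relationship to previous studies}

In \cite{YY}, as in \cite{IH} and in the argmax theorem of Cox \cite{Cox}, convergence of the local field under a given normalization is a hypothesis. In \cite{YY} it is verified by Taylor expansion. In Theorems \ref{thmA} and \ref{thmB} the corresponding convergence is a conclusion, and $U$ is constructed from the model.

Le Cam \cite{LeCam73} showed that limits of rescaled experiments, if they exist, are translation invariant at almost every point. Strasser \cite{StrScale} studied their scale invariance. These results are the precursors of Theorem \ref{thmMain}(i), in which existence is proved and the translations need not commute. Watanabe's theory \cite{Watanabe} gives limits of the type of Theorem \ref{thmB}(i) at singular points of analytic models. Recent limit theorems at singular points, such as \cite{Ekvall,LPRH}, also rely on smoothness of the density in the parameter.

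\subsection{Example: generalized inverse Gaussian distribution}

Let $f(x;\lambda,a,b)=x^{\lambda-1}\exp\{-(a^2/x+b^2x)/2\}$ for $x>0$. Let $\Theta$ be a compact box in $(0,\infty)\times[0,\infty)\times(0,\infty)$, with the uniform prior, and let $\psi=a$. The true value is the gamma distribution $\theta^*=(\lambda^*,0,b^*)$, with $\lambda^*$ and $b^*$ interior. For $\lambda^*>2$, the maximum likelihood estimator of $a$ has rate $n^{-1/4}$ \cite[Section 2.5]{YY}. We take $0<\lambda^*<2$, where the score for $a^2$ has infinite variance.

For $u\in\bbR\times[0,\infty)\times\bbR$ put
\[
\theta_t(u)=\big(\lambda^*+t^{-1/2}u_1,\ t^{-1/(2\lambda^*)}u_2,\ b^*+t^{-1/2}u_3\big).
\]
Let $g_\theta=\sqrt{f(\cdot,\theta)}$. At $\theta=\theta_t(u)$ we have
\[
\sqrt t\,(g_\theta-g_{\theta^*})=\sqrt t\,(g_{(\lambda,0,b)}-g_{\theta^*})-\sqrt t\,g_{(\lambda,0,b)}\big(1-e^{-a^2/(4x)}\big).
\]
The first term converges in $L^2$ to $(u_1\log x-u_3b^*x)g_{\theta^*}/2$. After the isometry of $L^2$ given by $x=t^{-1/\lambda^*}y$, the second converges in $L^2$ to $y^{(\lambda^*-1)/2}(1-e^{-u_2^2/(4y)})$, because $\lambda^*<2$. In the variable $x$ it therefore converges weakly to zero. Thus, locally uniformly in $(u,v)$,
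\begin{align*}
t\,h\big(\theta_t(u),\theta_t(v)\big)^2\to{}&\tfrac14{\rm Var}\big[(u_1-v_1)\log X_1-(u_3-v_3)b^*X_1\big]\\
&+\|g_{\theta^*}\|^{-2}\int_0^\infty y^{\lambda^*-1}\big(e^{-u_2^2/(4y)}-e^{-v_2^2/(4y)}\big)^2dy .
\end{align*}
The limit is continuous, and positive for $u\ne v$. Every $\theta\neq\theta^*$ equals $\theta_s(u)$ for some $s$ and some $u$ with $\max_i|u_i|=1$. Hence $\Theta_t(1)$ lies between the images under $\theta_t$ of two fixed bounded neighborhoods of $0$, for large $t$. This gives [L1] and [L2], with $r_n\asymp n^{-1/(2\lambda^*)}$. By Theorem \ref{thmB}, $n^{1/(2\lambda^*)}\hat a_n$ converges with all moments to an a.s.\ positive random variable.

\subsection{Example: overfitted Gaussian mixtures}

Consider mixtures of $k$ standard Gaussian densities on $\bbR^\sfd$ with means in a fixed ball, under the uniform prior. The true mixture may have fewer than $k$ components. Condition [L1] is the local entropy bound of Gassiat and van Handel \cite[Theorem 3.3, Example 3.4]{GvH}. Since $h(\theta,\theta')\le C|\theta-\theta'|^{1/2}$, Condition [L2] holds for every coordinate $\psi$. So Theorem \ref{thmB} applies at every true value.

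\section{Estimation at almost every parameter value}

\subsection{Asymptotic behavior of the Bayes estimator}

The following conditions refer neither to a particular $\theta^*$ nor to any local behavior of the density.
\begin{description}
\item[{[G1]}] $\Theta$ is compact, and $\theta\mapsto P_\theta$ is injective and continuous for $h$. The prior density is positive almost everywhere on $\Theta$.
\item[{[G2]}] $\sup_\theta\int\{p(x,\theta)^\eta+|x|^\eta\}\,p(x,\theta)\,\mu(dx)<\infty$ for some $\eta>0$.
\item[{[G3]}] $\psi$ is not constant on any non-empty open subset of $\bbR^\sfp$ contained in $\Theta$.
\end{description}
We call $(\theta_n)$ a \emph{local sequence} if $h_n(\theta_n,\theta^*)$ is bounded.

\begin{theorem}\label{thmMain}
Assume {\rm[T]} and {\rm[G1]--[G3]}. For every $\theta^*$ outside a countable union of definable sets of dimension less than $\sfp$, and so for almost every $\theta^*$, Conditions {\rm[L1]} and {\rm[L2]} hold, and so do the following statements.
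\begin{description}
\item[(i)] $U$ is a simply connected nilpotent Lie group with identity $o$, the $\sigma_c$ are automorphisms, and
\[
H_\alpha(uu_0,\dots,uu_k)=H_\alpha(u_0,\dots,u_k)\qquad(u,u_0,\dots,u_k\in U).
\]
The limit $\bar\psi(\gamma)=\lim_t\psi_t(\gamma(t))$ extends to a nonzero continuous homomorphism $\bar\psi:U\to\bbR$. The measure $\nu$ is the image of a Haar measure under $u\mapsto(u,\bar\psi(u))$.
\item[(ii)] $r_n=n^{-\beta/2}\ell(n)$, where $\beta\ge1$ and $\ell$ is slowly varying. The variable $\xi$ in {\rm(\ref{xi})} is not constant. For every local sequence, under $P^n_{\theta_n}$ and with convergence of all moments,
\[
r_n^{-1}\big(\hat\psi_n-\psi(\theta_n)\big)\overset{d}{\to}\xi .
\]
\item[(iii)] For every sequence of estimators $T_n$,
\[
\lim_{R\to\infty}\ \liminf_{n\to\infty}\ \sup_{\theta\in\Theta_n(R)}r_n^{-2}E_\theta\big[(T_n-\psi(\theta))^2\big]\ge E[\xi^2].
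\]
For $T_n=\hat\psi_n$ the supremum converges to $E[\xi^2]$ for every $R$.
\item[(iv)] For every local sequence, under $P^n_{\theta_n}$, the posterior probability $\Pi_n\big(\psi\le\psi(\theta_n)\big)$ converges in distribution to the uniform law on $[0,1]$.
\end{description}
\end{theorem}

By (iv), the interval between the posterior $a$- and $b$-quantiles of $\psi$ has asymptotic coverage $b-a$. Neither this interval nor $\hat\psi_n$ requires knowledge of the rate or of the limit experiment.

\begin{remark}
(a) On compact parameter sets with an injective parametrization, the theorem covers Weibull, gamma and beta laws with unknown endpoints and arbitrary unknown shapes. It also covers uniform laws on unknown polytopes or ellipsoids, and regression models with an unknown threshold surface or frontier and a definable design density. Several kinds of singularity may be present at once.

(b) The theorem does not compute $\beta$ or the group, and we do not prove that $\dim U=\sfp$. Dependent observations, infinite discrete sample spaces and misspecified models are not treated.
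\end{remark}

\subsection{Models with a prescribed limit group}

A Lie group with contracting automorphisms has a positively graded Lie algebra \cite{Siebert}. We show that, conversely, every simply connected group $\mathcal N$ with a positively graded Lie algebra occurs in Theorem \ref{thmMain}(i). The Heisenberg group is the first noncommutative example.

Identify $\mathcal N$ with $\bbR^\sfp$ by exponential coordinates, so that the product is polynomial and Lebesgue measure is invariant. The dilations are $\Delta_s={\rm diag}(s^{w_1},\dots,s^{w_\sfp})$, and we may assume $w_i\ge1$. Put $w=\sum_iw_i$. By Hebisch and Sikora \cite{HebSik}, the gauge $\|\cdot\|$ of a small Euclidean ball with respect to $\Delta_s$ is symmetric and subadditive. It is also definable. Choose $a$ with $\max(0,w-2)<a<w$, let $\Theta$ be a closed Euclidean ball, and put
\[
f(x,\theta)=\|\theta^{-1}x\|^{-a}e^{-\|\theta^{-1}x\|}\qquad(x\ne\theta),\qquad f(\theta,\theta)=0.
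\]
Then [T] and [G1]--[G3] hold for the uniform prior and any coordinate $\psi$.

Let $\theta^*$ be interior and $s=t^{-1/(w-a)}$. The substitution $x=\theta^*\Delta_sy$ gives, locally uniformly in $(u,v)$,
\[
t\,h(\theta^*\Delta_su,\theta^*\Delta_sv)^2\to c\int\big(\|u^{-1}y\|^{-a/2}-\|v^{-1}y\|^{-a/2}\big)^2dy=:d_0(u,v)^2 .
\]
Indeed, the poles are square integrable because $a<w$. At infinity, subadditivity bounds the integrands by $C\|y\|^{-a-2}$ uniformly in $s$, and $a+2>w$. As in Section 2.4, it follows that $\Delta_{1/s}\big((\theta^*)^{-1}\gamma(t)\big)$ is bounded for each $\gamma\in\calc$. Being definable, it converges. So $U$ is isometric to $(\mathcal N,d_0)$, and $d_0$ is left invariant and induces the usual topology. Connected nilpotent Lie groups that are isometric for such distances are isomorphic, by Kivioja and Le Donne \cite{KL}. Hence the group in Theorem \ref{thmMain} is $\mathcal N$.

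\section{Proof of Theorems \ref{thmA} and \ref{thmB}}

From now on $c,C,K$ denote positive constants that may change from line to line. We often use
\begin{equation}\label{tv}
\|P^n_\theta-P^n_{\theta'}\|_1\le2h_n(\theta,\theta').
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmA}]
The functions $h_t(\gamma(t),\gamma'(t))$ and $tD_\alpha(\gamma_0(t),\dots,\gamma_k(t))$ are almost definable in $t$, so they converge in $[0,\infty]$. The first limit is finite. The Hellinger transform of $(P^n_{\theta_0},\dots,P^n_{\theta_k})$ is $(1-D_\alpha)^n=e^{-nD_\alpha}+O(1/n)$. By H\"older's inequality and (\ref{tv}), replacing $\theta_j$ by $\theta_j'$ changes it by at most
\begin{equation}\label{holder}
\big(2h_n(\theta_j,\theta_j')\big)^{\alpha_j}\qquad(\alpha_j>0).
\end{equation}
Hence $H_\alpha$ is uniformly continuous and extends to $U$.

For a finite parameter set, pointwise convergence of Hellinger transforms is equivalent to weak convergence of the experiments, and it implies convergence in law of the likelihood ratios. Moreover, every consistent family of finite experiments comes from a single experiment. For these facts see \cite[Chapter 3]{LeCam} and \cite{StrBook}. They give $(Q_u)$ and the convergence. The assertions on $\sigma_c$ follow on replacing $t$ by $ct$.
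\end{proof}

Since $H_{(1/2,1/2)}=e^{-d^2/2}$, we have $E|Z_u(v)-Z_u(v')|\le2d(v,v')$. When $U$ is separable, we choose $Z_u$ jointly measurable.

\begin{lemma}\label{lemRV}
Let $g$ be almost definable, bounded and nondecreasing on $(0,\infty)$, with $g(\ep)\ge\ep^K$ for small $\ep$. Then there is $q\ge0$ such that $g(R\ep)/g(\ep)\to R^q$ as $\ep\to0$, for all $R>0$. Also $g(R\ep)\le CR^{K'}g(\ep)$ for some $K'$, all $\ep>0$ and all $R\ge1$.
\end{lemma}
\begin{proof}
The limit $L(R)$ of the ratio exists in $[0,\infty]$ and is nondecreasing in $R$. We have $L(2)\le2^K$, since otherwise $g(2^{-j})$ would decay too fast. Thus $L$ is finite, positive and multiplicative, so it is a power. It also follows that $g(2\ep)\le Cg(\ep)$ for all $\ep>0$.
\end{proof}

In the rest of this section we assume [T], [L1] and [L2]. Lemma \ref{lemRV} applies to $V(\theta^*,\cdot)$ and $\omega(\theta^*,\cdot)$. We call their indices $q$ and $\beta$. In particular,
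\begin{equation}\label{poly}
\pi\big(\Theta_t(R)\big)\le CR^Km_t,\qquad\sup_{\Theta_t(R)}|\psi_t|\le CR^K\qquad(R\ge1).
\end{equation}

\begin{lemma}\label{lemNet}
Closed balls in $U$ are compact. There are $R_n\to\infty$ and Borel maps $\iota_n:\Theta_n(R_n)\to U$ such that
\[
\sup_{\theta,\theta'\in\Theta_n(R_n)}\big|d(\iota_n\theta,\iota_n\theta')-h_n(\theta,\theta')\big|\to0,\qquad\iota_n\gamma(n)\to\gamma\quad(\gamma\in\calc).
\]
The image $\nu_n$ of $m_n^{-1}\pi|_{\Theta_n(R_n)}$ under $(\iota_n,\psi_n)$ converges vaguely to a Radon measure $\nu$ on $U\times\bbR$.
\end{lemma}
\begin{proof}
Fix $R$ and $\delta$, and let $S_t=\{\theta;\ \sqrt t\rho(\theta^*,\theta)\le R\}$. Then $\Theta_t(R)\subset S_t\subset\Theta_t(3R)$. By [L1] there are $N$ points $\theta_j\in S_t$, with $N$ independent of $t$, such that every $\theta\in S_t$ satisfies $\sqrt t\rho(\theta,\theta_j)\le\delta/2$ for some $j$. This condition is definable. So definable choice gives $N$ curves in $\calc$ whose values form a $\delta$-net of $\Theta_t(R)$ for $h_t$. These curves also form a $\delta$-net of $\{\gamma;\ d(o,\gamma)<R\}$. As $U$ is complete, its closed balls are compact.

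List $o$ and all these curves, for $R=1/\delta=1,2,\dots$, as $\gamma_0=o,\gamma_1,\gamma_2,\dots$. This sequence is dense in $U$. Choose $k_n\to\infty$ so slowly that
\[
\max_{i,j\le k_n}|h_n(\gamma_i(n),\gamma_j(n))-d(\gamma_i,\gamma_j)|\to0 .
\]
Let $\iota_n\theta$ be the first $\gamma_j$, $j\le k_n$, that minimizes $h_n(\theta,\gamma_j(n))$. This minimum tends to zero uniformly on $\Theta_n(R)$ for each $R$, and hence on $\Theta_n(R_n)$ if $R_n\to\infty$ slowly enough. The two assertions on $\iota_n$ follow.

By (\ref{poly}), the $\nu_n$ are bounded on compact sets. By the Stone--Weierstrass theorem, it is enough to prove convergence on test functions $F(d(u,\gamma_0),\dots,d(u,\gamma_k),y)$, where $F\ge0$ is continuous, piecewise linear and compactly supported. Up to $o(1)$, the integral of such a function is the value at $t=n$ of
\[
m_t^{-1}\int F\big(h_t(\theta,\gamma_0(t)),\dots,h_t(\theta,\gamma_k(t)),\psi_t(\theta)\big)\,\pi(d\theta).
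\]
Replace $h$ by a definable approximation within the factor $e^{\pm\ep}$, where $\ep\le1$. By (\ref{poly}), this changes the expression by at most $C\ep$, uniformly in $t$. The new expression is almost definable by Lemma \ref{lemInt}, so it converges. Now let $\ep\to0$.
\end{proof}

\begin{lemma}\label{lemPost}
Let $(\theta_n)$ be a local sequence with $\iota_n\theta_n\to u$. Suppose that, for all large $n$,
\begin{equation}\label{mass}
\pi\big(B(\theta_n,\delta/\sqrt n)\big)\ge c\,\delta^Km_n\qquad(0<\delta\le1).
\end{equation}
Put $Z_n(\theta)=\prod_ip(X_i,\theta)/p(X_i,\theta_n)$ and
\[
I_n(\varphi)=m_n^{-1}\int_{\Theta_n(R_n)}\varphi(\iota_n\theta,\psi_n(\theta))Z_n(\theta)\,\pi(d\theta),\qquad
I(\varphi)=\int\varphi(v,y)Z_u(v)\,\nu(dv,dy).
\]
Then the following hold under $P^n_{\theta_n}$.
\begin{description}
\item[(i)] $I_n(\varphi)\to I(\varphi)$ in law, jointly for finitely many $\nu$-a.e.\ continuous Borel functions $\varphi$ with $|\varphi|\le C(1+|y|)$. Also $I(1+|y|)<\infty$ and $I(1)>0$ a.s.
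\item[(ii)] $m_n^{-1}\int_{\Theta\setminus\Theta_n(R_n)}(1+|\psi_n|)Z_n\,d\pi\to0$ in probability.
\item[(iii)] Every moment of $\int\psi_n\,d\Pi_n$ is bounded as $n\to\infty$.
\end{description}
\end{lemma}
\begin{proof}
The tail bound uses the square-root argument of Walker \cite{Walker}. Let $A\subset\Theta$ have $h_n$-diameter at most $s$ and $h_n$-distance at least $3s$ from $\theta_n$. Hellinger balls are convex, so every mixture of $\{P_\theta;\ \theta\in A\}$ is at Hellinger distance at least $2s/\sqrt n$ from $P_{\theta_n}$. Adding one observation multiplies $\int_AZ_n\,d\pi$ by the likelihood ratio of such a mixture, which depends only on the earlier observations. Conditioning successively, we get
\[
E\Big(\int_AZ_n\,d\pi\Big)^{1/2}\le\pi(A)^{1/2}e^{-2s^2}.
\]
Let $R\ge1+4\sup_nh_n(\theta_n,\theta^*)$. By [L1], the shell $\Theta_n(2R)\setminus\Theta_n(R)$ is the union of a bounded number of such sets with $s=R/4$. We sum over dyadic shells, using (\ref{poly}) and the subadditivity of the square root. This gives
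\begin{equation}\label{tail}
E\big[T_n(R)^{1/2}\big]\le Ce^{-R^2/9},\qquad T_n(R)=m_n^{-1}\int_{\Theta\setminus\Theta_n(R)}(1+|\psi_n|)Z_n\,d\pi ,
\end{equation}
and (ii) follows.

Next, $E|Z_n(\theta)-1|\le2\delta$ on $B(\theta_n,\delta/\sqrt n)$, by (\ref{tv}). As in \cite[Chapter I]{IH}, Markov's inequality and (\ref{mass}) then give
\begin{equation}\label{denom}
P\big[J_n<c\,\delta^K/2\big]\le4\delta\qquad(0<\delta\le1),\qquad J_n=m_n^{-1}\int Z_n\,d\pi .
\end{equation}
We have $|\int\psi_n\,d\Pi_n|\le CR^K+T_n(R)/J_n$. Comparing both $T_n(R)$ and $J_n$ with $e^{-R^2/9}$, we find from (\ref{tail}) and (\ref{denom}) that $P[T_n(R)>J_n]\le Ce^{-cR^2}$. This proves (iii).

For (i), suppose first that $\varphi$ has compact support. Take a finite partition of unity $(\chi_j)$ on the projection of this support to $U$, with $\chi_j$ supported within distance $\delta$ of a curve $\gamma_j\in\calc$. By (\ref{tv}), $I_n(\varphi)$ is within $C\delta+o(1)$ in $L^1$ of
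\[
\sum_jZ_n(\gamma_j(n))\int\varphi\chi_j\,d\nu_n .
\]
Since $h_n(\theta_n,\gamma(n))\to d(u,\gamma)$ for all $\gamma\in\calc$, (\ref{holder}) shows that the Hellinger transforms of $(\theta_n,\gamma_1(n),\gamma_2(n),\dots)$ converge to those of $(u,\gamma_1,\gamma_2,\dots)$. So the sum converges in law to $\sum_jZ_u(\gamma_j)\int\varphi\chi_j\,d\nu$. This is within $C\delta$ in $L^1$ of $I(\varphi)$. Let $\delta\to0$. The argument applies to linear combinations, so the convergence is joint.

By Fatou's lemma, the bound (\ref{tail}) passes to the limit. Together with (\ref{poly}), it removes the restriction on the support and gives $I(1+|y|)<\infty$. Finally, (\ref{denom}) gives $I(1)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
For $\theta_n=\theta^*$, (\ref{mass}) follows from Lemma \ref{lemRV}, because $\pi(B(\theta^*,\ep))\ge V(\theta^*,\ep/3)$. Apply Lemma \ref{lemPost} to $\varphi=1$, to $\varphi=y$, and to bounded continuous functions of $y$.
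\end{proof}

\section{Proof of Theorem \ref{thmMain}}

Let $A\subset\Theta\times(0,\infty)$ be definable. By cell decomposition, there is a definable set $E_A$ of dimension less than $\sfp$ such that every $\theta^*\in\Theta\setminus E_A$ has the following property:
\begin{equation}\label{gen}
\text{for some neighborhood $O$ of $\theta^*$ and some $\ep_0>0$, $A$ contains or is disjoint from $O\times(0,\ep_0)$.}
\end{equation}
We use (\ref{gen}) for countably many sets $A$, none of which depends on $\theta^*$, and we take $\theta^*$ outside all the $E_A$. Discarding one more set of lower dimension, we assume that $\theta^*$ is interior, that the prior density is continuous and positive near $\theta^*$, and that $\psi$ is $C^1$ with nonzero gradient near $\theta^*$. By [G1], $h$ induces the Euclidean topology on $\Theta$. The functions $V$ and $\omega$ are positive when $\theta$ is interior.

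Let $g(\theta,\ep)$ be almost definable. We may apply (\ref{gen}) to the sets $\{g_{1/l}<b\}$, where $g_{1/l}$ are the definable approximations of $g$ and $b$ is rational. Then
\begin{equation}\label{joint}
g(\theta,\ep)\ \text{has a limit in $[0,\infty]$ as }(\theta,\ep)\to(\theta^*,0).
\end{equation}
This will be used for countably many $g$.

\medskip\noindent{\bf Step 1: Condition [L2].}
We first show that $\Theta$ can be covered by $C\ep^{-K_0}$ sets of $h$-diameter at most $\ep$, for some $K_0$ and all $\ep\le1$. By [G2], the function $p(\cdot,\theta)$ is within $CL^{-\eta}$ in $L^1(\mu)$ of $\min(p(\cdot,\theta),L)1_{\{|x|\le L\}}$. The subgraphs of these truncations belong to one definable family, so their Vapnik--Chervonenkis dimension is bounded independently of $L$ \cite[Chapter 5]{vdD}. By \cite[Theorem 2.6.7]{vdVW}, the truncations can be covered by $(CL^{\sfd+1}/\ep^2)^{K}$ balls of radius $\ep^2/4$ in $L^1(\mu)$. Take $L$ to be a large multiple of $\ep^{-2/\eta}$, and use that $h^2$ is at most the $L^1$ distance.

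A covering set that contains $\theta$ has prior mass at most $V(\theta,\ep)$. Hence
\[
\pi\{\theta;\ V(\theta,\ep)\le2\ep^{K_0+1}\}\le C\ep .
\]
Let $g$ be definable with $g\le V\le2g$. The set $\{g<\ep^{K_0+1}\}$ cannot contain $O\times(0,\ep_0)$, since $\pi(O)>0$. By (\ref{gen}), $V(\theta^*,\ep)\ge\ep^{K_0+1}$ for small $\ep$. For small $\ep$, the set $\{\rho(\theta^*,\cdot)\le\ep\}$ lies in a small neighborhood of $\theta^*$ and in the slab $|\psi-\psi(\theta^*)|\le\omega(\theta^*,\ep)$. So $V(\theta^*,\ep)\le C\omega(\theta^*,\ep)$, and [L2] holds.

\medskip\noindent{\bf Step 2: Conditions [L1] and (\ref{mass}), and the function $\bar\psi$.}
By Lemma \ref{lemRV} and (\ref{joint}), for rational $R$, and then by monotonicity for all $R>0$,
\begin{equation}\label{urv}
\frac{V(\theta,R\ep)}{V(\theta,\ep)}\to R^q,\qquad\frac{\omega(\theta,R\ep)}{\omega(\theta,\ep)}\to R^\beta\qquad\text{as }(\theta,\ep)\to(\theta^*,0).
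\end{equation}
If $h(\theta,\theta')<R\ep$, then the triangle inequality for $h$ gives
\begin{equation}\label{comp}
V(\theta',\ep)\le V\big(\theta,(R+2)\ep\big),\qquad\omega(\theta',\ep)\le2\,\omega\big(\theta,(R+2)\ep\big).
\end{equation}
By (\ref{urv}), $V(\theta,2\ep)\le CV(\theta,\ep)$ for $\theta$ near $\theta^*$ and $\ep$ small. Iterating this and using (\ref{comp}), we get, for each $R$ and all small $\ep$,
\[
\pi\big(B(\theta,\delta\ep)\big)\ge c_R\,\delta^KV(\theta^*,\ep)\qquad\big(\theta\in B(\theta^*,R\ep),\ 0<\delta\le1\big).
\]
Thus (\ref{mass}) holds for every local sequence. The same bound limits the size of any $\delta\ep$-separated subset of $B(\theta^*,\ep)$, because the balls of radius $\delta\ep/2$ around its points are disjoint and lie in $B(\theta^*,2\ep)$. This gives [L1] for small $\ep$, and compactness gives it for the other $\ep$. All of Section 4 now applies.

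We claim that $\beta\ge1$. Otherwise take a rational $b\in(\beta,1)$, so that $\omega(\theta^*,\ep)>\ep^b$ for small $\ep$. By (\ref{gen}), there is a sign such that, for all $(\theta,\ep)\in O\times(0,\ep_0)$, some $\theta'$ satisfies
\[
\rho(\theta,\theta')\le\ep,\qquad\pm\big(\psi(\theta')-\psi(\theta)\big)>\ep^b .
\]
Start at $\theta^*$ and repeat such steps. Since $\psi$ is bounded, we leave $O$ within $C\ep^{-b}$ steps, at $h$-distance at most $C\ep^{1-b}$ from $\theta^*$. For small $\ep$ this contradicts [G1].

Let $\theta,\theta'\in\Theta_t(R)$ and $h_t(\theta,\theta')\le\delta$. By (\ref{urv}) and (\ref{comp}),
\[
|\psi_t(\theta)-\psi_t(\theta')|\le\omega(\theta,\delta t^{-1/2})/r_t\le C_R\,\delta^\beta+o(1),
\]
uniformly in $\theta$ and $\theta'$. The limit $\bar\psi(\gamma)$ exists by definability, and by this bound it extends continuously to $U$. Using finite nets, we also get $\psi_n-\bar\psi\circ\iota_n\to0$ uniformly on each $\Theta_n(R)$. So $\nu$ is carried by the graph of $\bar\psi$, and from now on we regard $\nu$ as a measure on $U$.

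Definable choice gives a curve with $\sqrt t\rho(\theta^*,\gamma(t))\le1$ and $|\psi_t(\gamma(t))|\ge1/2$. Hence $\bar\psi\not\equiv0$. Regular variation of $r_t$ gives
\begin{equation}\label{psiscale}
\bar\psi(\sigma_cu)=c^{\beta/2}\bar\psi(u).
\end{equation}

\medskip\noindent{\bf Step 3: the measure $\nu$.}
Let $U(u,R)$ denote an open ball in $U$. Replace $\rho$ in the definition of $V$ by a definable approximation of $h$ within the factor $e^{\pm1/l}$. The first limit in (\ref{urv}) still holds. The index is the same, because $q=\lim_{\ep\to0}\log V(\theta^*,\ep)/\log\ep$. Letting $l\to\infty$, we obtain
\[
\pi\big(B(\theta,R\ep)\big)\big/\pi\big(B(\theta,\ep)\big)\to R^q\qquad\text{as }(\theta,\ep)\to(\theta^*,0).
\]
Take $\theta=\gamma(n)$ and $\ep=n^{-1/2}$. By Lemma \ref{lemNet} and (\ref{mass}), $\nu(U(\gamma,R))=c(\gamma)R^q$ with $c(\gamma)>0$. This holds first for the radii whose spheres are $\nu$-null, and then for all $R$ by monotonicity. Since
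\[
U\big(o,R-d(o,\gamma)\big)\subset U(\gamma,R)\subset U\big(o,R+d(o,\gamma)\big),
\]
letting $R\to\infty$ gives $c(\gamma)=c(o)$. By density,
\begin{equation}\label{unif}
\nu\big(U(u,R)\big)=c(o)R^q\qquad(u\in U,\ R>0).
\end{equation}
In particular all spheres are $\nu$-null. On a separable metric space, two measures that each give a finite positive mass to every ball, depending only on its radius, are proportional \cite[Theorem 3.4]{Mattila}. Hence every surjective isometry of $U$ preserves $\nu$.

\medskip\noindent{\bf Step 4: homogeneity.}
Let $G$ be the group of bijections $a$ of $U$ that preserve every $H_\alpha$ and for which $\bar\psi\circ a-\bar\psi$ is constant. It is a closed subgroup of the isometry group of $U$. Since closed balls are compact, $G$ is locally compact and acts properly. We show that it acts transitively.

For rational $\alpha$, fix definable approximations $D^{(l)}_\alpha$ of $D_\alpha$ within the factor $e^{\pm1/l}$. Given $k$, $l$ and a finite set $\mathcal A$ of rational weights, let $\Phi(t;\theta_0,\dots,\theta_k)$ be the vector with entries
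\[
\exp\big(-tD^{(l)}_\alpha(\theta_0,\dots,\theta_k)\big)\quad(\alpha\in\mathcal A),\qquad
\frac{\psi(\theta_j)-\psi(\theta_0)}{\omega(\theta_0,t^{-1/2})}\quad(1\le j\le k).
\]
Here $\theta_0$ is interior. For each open box $J$ with rational vertices, the set
\[
\big\{(\theta_0,t^{-1/2});\ \Phi(t;\theta_0,\dots,\theta_k)\in J\text{ for some }\theta_1,\dots,\theta_k\big\}
\]
is definable. There are countably many such sets, and we apply (\ref{gen}) to them.

Let $\gamma,\gamma'\in\calc$, and let $(\gamma_j)$ be the dense sequence from Lemma \ref{lemNet}. By (\ref{urv}) and (\ref{comp}), the limit $s(\gamma)=\lim_t\omega(\gamma(t),t^{-1/2})/r_t$ lies in $(0,\infty)$. Choose a small box $J$ around $\lim_t\Phi(t;\gamma(t),\gamma_1(t),\dots,\gamma_k(t))$. Both $\gamma(t)$ and $\gamma'(t)$ tend to $\theta^*$. Therefore (\ref{gen}) and definable choice give definable curves $\gamma_1',\dots,\gamma_k'$ such that
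\[
\Phi\big(t;\gamma'(t),\gamma_1'(t),\dots,\gamma_k'(t)\big)\in J\qquad\text{for large }t.
\]
Suppose that $\mathcal A$ contains the weights that give the pairwise distances, that $l$ is large and that $J$ is small. Then $\gamma_j'\in\calc$, and $d(\gamma',\gamma_j')$ is close to $d(\gamma,\gamma_j)$.

Now let $k,l\to\infty$, let $\mathcal A$ exhaust the rational weights, and let $J$ shrink. By compactness of closed balls, each $\gamma'_j$ converges along a diagonal subsequence. Call the limit $a(\gamma_j)$. The map $a$ extends to an isometric embedding $a:U\to U$ with $a(\gamma)=\gamma'$ and
\begin{equation}\label{scale}
\bar\psi\circ a-\bar\psi(\gamma')=s\,\big(\bar\psi-\bar\psi(\gamma)\big),\qquad s=s(\gamma')/s(\gamma).
\end{equation}
It preserves $H_\alpha$ for rational $\alpha$. It then preserves every $H_\alpha$, since a Hellinger transform is continuous on each open face of the simplex.

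Exchanging $\gamma$ and $\gamma'$ gives a second embedding $a'$, and $a\circ a'$ fixes $\gamma'$. An isometric embedding of a compact metric space into itself is onto. Applied to the closed balls around $\gamma'$, this shows that $a$ is onto.

Take $\gamma=o$. By (\ref{psiscale}), $\sup_{U(o,R)}|\bar\psi|=MR^\beta$ with $0<M<\infty$. By (\ref{scale}), $\sup_{U(\gamma',R)}|\bar\psi-\bar\psi(\gamma')|=sMR^\beta$. The ratio of these two suprema tends to $1$ as $R\to\infty$, so $s=1$. Thus $a\in G$. The orbit $Go$ is closed and contains $\calc$, so it equals $U$.

\medskip\noindent{\bf Step 5: proof of (i).}
We first show that $(c,u)\mapsto\sigma_cu$ is continuous. For $\gamma\in\calc$, the function
\[
g(c)=d(\sigma_c\gamma,\gamma)=\lim_{t\to\infty}h_t\big(\gamma(t/c),\gamma(t)\big)
\]
is almost definable, so it has a limit as $c\downarrow1$. We have $d(\sigma_c\gamma,\sigma_{c'}\gamma)=\sqrt{c'}\,g(c/c')$. If the limit were positive, the points $\sigma_c\gamma$, for $c>1$ close to $1$, would form an infinite, bounded, uniformly separated set. This is impossible, so $c\mapsto\sigma_c\gamma$ is continuous. Joint continuity on $U$ follows because $\sigma_c$ multiplies distances by $\sqrt c$.

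By (\ref{selfsim}) and (\ref{psiscale}), the maps $\tau_c(a)=\sigma_ca\sigma_c^{-1}$ form a continuous one-parameter group of automorphisms of $G$. The stabilizer $G_o$ of $o$ is compact and $\tau$-invariant, and $G/G_o$ is homeomorphic to $U$. Also $\tau_c(a)o=\sigma_c(ao)\to o$ as $c\to0$.

We now use the following theorem of Hazod and Siebert \cite{HS,Siebert}. Let $(\tau_c)_{c>0}$ be a continuous one-parameter automorphism group of a locally compact group $G$. Let $G_o$ be a compact invariant subgroup such that $\tau_c(a)G_o\to G_o$ as $c\to0$, for all $a\in G$. Then $N=\{a;\ \tau_c(a)\to e\text{ as }c\to0\}$ is a closed normal subgroup and a simply connected nilpotent Lie group, and $G=N\rtimes G_o$.

Hence $a\mapsto ao$ identifies $N$ with $U$. Under this identification $\sigma_c$ becomes $\tau_c$, and left translations belong to $G$. They therefore preserve $H_\alpha$, and $\bar\psi(uv)=\bar\psi(u)+\bar\psi(v)$. By Step 3 they preserve $\nu$, so $\nu$ is a Haar measure.

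\medskip\noindent{\bf Step 6: proof of (ii).}
Passing to a subsequence, we may assume $\iota_n\theta_n\to u$. By Lemma \ref{lemPost}, with convergence of all moments,
\[
\frac{\hat\psi_n-\psi(\theta_n)}{r_n}\overset{d}{\to}\frac{\int(\bar\psi-\bar\psi(u))Z_u\,d\nu}{\int Z_u\,d\nu}.
\]
By (i), the field $(Z_u(uv))_{v\in U}$ has the same law as $Z$. The substitution $v\mapsto uv$ then shows that the limit has the law of $\xi$.

Choose $\gamma\in\calc$ with $\bar\psi(\gamma)\ne0$. If $\xi$ were constant, then $(\hat\psi_n-\psi(\theta^*))/r_n$ would converge to different constants under $P^n_{\theta^*}$ and $P^n_{\gamma(n)}$. These laws would be asymptotically singular. But their affinity tends to $e^{-d(o,\gamma)^2/2}>0$.

\medskip\noindent{\bf Step 7: proof of (iii) and (iv).}
For a Borel set $A\subset U$ that contains a ball around $o$, put
\[
\xi_A=\frac{\int_A\bar\psi Z\,d\nu}{\int_AZ\,d\nu},\qquad F_A=\frac{\int_{A\cap\{\bar\psi\le0\}}Z\,d\nu}{\int_AZ\,d\nu}.
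\]
The denominator is a.s.\ positive, by the argument that gave (\ref{denom}). Since $\int(1+|\bar\psi|)Z\,d\nu<\infty$, we have $(\xi_A,F_A)\to(\xi,F_U)$ a.s.\ as $L\to\infty$, uniformly over $A\supset U(o,L)$. The level sets of $\bar\psi$ are $\nu$-null, since $\bar\psi$ is a nonzero continuous homomorphism of a connected Lie group. As in Step 6, it follows that $\Pi_n(\psi\le\psi(\theta_n))\to F_U$ in law for every local sequence.

Fix $R>L>0$. Let $\pi_n^R$ be the prior conditioned on $\Theta_n(R)$, with posterior $\Pi_n^R$ and posterior mean $\hat\psi_n^R$. Let $\theta_n\in\Theta_n(R-L)$, and suppose $\iota_n\theta_n\to u$. Since spheres are $\nu$-null, Lemma \ref{lemPost} and invariance give, under $P^n_{\theta_n}$,
\begin{equation}\label{restr}
\Big(\frac{\hat\psi_n^R-\psi(\theta_n)}{r_n},\ \Pi_n^R\big(\psi\le\psi(\theta_n)\big)\Big)\overset{d}{\to}(\xi_A,F_A),\qquad A=u^{-1}U(o,R)\supset U(o,L).
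\end{equation}
Every sequence in $\Theta_n(R-L)$ has a subsequence of this kind. Also, by (\ref{unif}),
\begin{equation}\label{folner}
\pi_n^R\big(\Theta_n(R-L)\big)\to(1-L/R)^q .
\end{equation}

The supremum in (iii) is at least the Bayes risk under $\pi_n^R$, and this risk is minimized by $\hat\psi_n^R$. By (\ref{restr}), (\ref{folner}) and Fatou's lemma, its lower limit is at least
\[
(1-L/R)^q\inf_{A\supset U(o,L)}E[\xi_A^2].
\]
Let $R\to\infty$ and then $L\to\infty$. By Fatou's lemma again, this gives the inequality in (iii). The assertion on $\hat\psi_n$ follows from (ii).

By [G3], the level sets of $\psi$ are Lebesgue null, so the posterior law of $\psi$ has no atoms. Therefore $\Pi_n^R(\psi\le\psi(\theta))$ is exactly uniform when $\theta$ is drawn from $\pi_n^R$ and the data from $P_\theta^n$. For a continuous $\varphi:[0,1]\to[0,1]$, (\ref{restr}) and (\ref{folner}) now give
\[
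\Big|\int_0^1\varphi(s)\,ds-E[\varphi(F_U)]\Big|\le\sup_{A\supset U(o,L)}\big|E[\varphi(F_A)]-E[\varphi(F_U)]\big|+1-(1-L/R)^q .
\]
Let $R\to\infty$ and then $L\to\infty$. We conclude that $F_U$ is uniform, which proves (iv). \qed

\section{Proof of Lemma \ref{lemInt}}

The proof adapts Rosenlicht's asymptotic integration in Hardy fields \cite{Rosenlicht} to families. Let $T_{\rm an}$ be the theory of the real field with restricted analytic functions and all real constants. In a model of $T_{\rm an}$, call an element \emph{finite} if its absolute value is bounded by an integer. Write $a\asymp b$ if $a/b$ and $b/a$ are finite, and let $v$ be the associated valuation. The value group is a $\mathbb Q$-vector space. A $T_{\rm an}$-submodel of an elementary extension of $\Ran$ contains $e^a$ for each of its finite elements $a$, and $\log a$ for each of its elements $a>0$ with $a\asymp1$.

We use two results of van den Dries, Macintyre and Marker \cite{DMM}; for the second see also \cite{vdD97}.
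\begin{description}
\item[(F1)] In an elementary extension of $\Ran$, a $T_{\rm an}$-submodel that is closed under $\exp$ and $\log$ is definably closed.
\item[(F2)] If a model of $T_{\rm an}$ is generated over a submodel by $k$ elements, then the quotient of the two value groups has dimension at most $k$.
\end{description}

\begin{lemma}\label{lemAI}
Let $M$ be an elementary extension of $\Ran$, and let $x\notin M$ lie in an elementary extension of $M$. If $g$ is an $M$-definable function with $g(x)>0$, then $F'(x)\asymp g(x)$ for some $M$-definable $F$.
\end{lemma}
\begin{proof}
Suppose not. Let $\calh$ be the definable closure of $M\cup\{x\}$. An $M$-definable property of an element of $\calh\setminus M$ holds on an open interval around it with endpoints in $M\cup\{\pm\infty\}$. We call this an $M$-interval.

Let $y=Y(x)\in\calh\setminus M$, where $Y$ is $M$-definable. Then $Y$ is a diffeomorphism on an $M$-interval around $x$. So $g(x)/|Y'(x)|=W(y)$ for a positive $M$-definable function $W$. By our supposition,
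\begin{equation}\label{noprim}
\text{no $M$-definable function $\Psi$ has }\Psi'(y)\asymp W(y).
\end{equation}
Put $\lambda=W'(y)/W(y)$. We claim that $\lambda\ne0$ and that there is $c\in M$ with
\begin{equation}\label{claim}
y-c\asymp1/\lambda,\qquad v(y-c)\notin v(M^\times).
\end{equation}

If $\lambda=0$, then $\Psi(y)=yW(y)$ contradicts (\ref{noprim}). So $s=W/W'$ is defined near $y$, and $(sW)'=(1+s')W$. By (\ref{noprim}), $1+s'(y)$ is infinitesimal or infinite. Hence there is an $M$-interval around $y$ on which $s$ is $C^1$ and of constant sign, and on which either $-2\le s'\le-1/2$ throughout or $|s'|\ge2$ throughout. Let $b$ be the endpoint toward which $|s|$ decreases. Since $|s'|\ge1/2$, we have $b\in M$, and $s$ has a limit $s_b\in M$ at $b$.

In the second case $|s(y)|\ge2|y-b|$. Then the derivative of $(y-b)W(y)$ is $\{1+(y-b)\lambda\}W(y)\asymp W(y)$, contrary to (\ref{noprim}). So the first case holds, and $|s(y)|=|s_b|+\kappa|y-b|$ with $1/2\le\kappa\le2$. Let $c$ be the point at distance $|s_b|$ from $b$ on the side away from $y$. Then $y-c\asymp s(y)=1/\lambda$.

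Suppose that $y-c\asymp m\in M^\times$. Then $|W'/W|\le C/|m|$ on an $M$-interval around $y$ of length at most $C|m|$, for an integer $C$. So $W(y)\asymp W(y^\circ)$ for any $y^\circ\in M$ in this interval, and $\Psi(y)=W(y^\circ)y$ contradicts (\ref{noprim}). This proves (\ref{claim}).

Put $y_0=x$. Given $y_k$, let $W_k$, $\lambda_k$ and $c_k$ be as above, and put $z_k=|y_k-c_k|$ and $y_{k+1}=\log z_k\in\calh\setminus M$. Then $W_{k+1}(y_{k+1})=z_kW_k(y_k)$, and differentiation gives
\begin{equation}\label{rec}
\lambda_{k+1}=1+(y_k-c_k)\lambda_k .
\end{equation}

We show that the $v(z_k)$ are linearly independent modulo $v(M^\times)$. Each $z_{k+1}$ is infinite, since otherwise $z_k\asymp e^{c_{k+1}}\in M$. Also $|c_{k+2}|<2\log z_{k+1}$, since otherwise $z_{k+2}\asymp c_{k+2}$. So $z_{k+2}\le3\log z_{k+1}$, and $z_{k+2}/z_{k+1}$ is infinitesimal. Now suppose $\prod_{j=i}^kz_j^{q_j}\asymp m\in M^\times$, with rational $q_j$ and $q_i\ne0$. Taking logarithms, we see that $\sum_{j=i}^kq_j(y_{j+1}-c_{j+1})$ differs from an element of $M$ by a finite amount. This sum is $\asymp z_{i+1}$, which is infinite. Hence $v(z_{i+1})\in v(M^\times)$, contrary to (\ref{claim}).

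For $S\subset\calh$, let $M\langle S\rangle$ be the $T_{\rm an}$-submodel generated by $M$ and $S$. Call a set $S$ of positive elements \emph{admissible} if their valuations are linearly independent modulo $v(M^\times)$ and $\log S\subset M\langle S\rangle$. By (F2), every positive element of $M\langle S\rangle$ is then a product of a positive element of $M$, rational powers of finitely many elements of $S$, and an element $\asymp1$. So $M\langle S\rangle$ is closed under $\log$.

The set $\{z_k;\ k\ge0\}$ is admissible. By Zorn's lemma it lies in a maximal admissible set $S$. Let $a\in M\langle S\rangle$. If $e^a\asymp b$ for some positive $b\in M\langle S\rangle$, then $a-\log b$ is finite, and so $e^a\in M\langle S\rangle$. If there were no such $b$, then $S\cup\{e^a\}$ would be a larger admissible set. Thus $M\langle S\rangle$ is also closed under $\exp$, and it equals $\calh$ by (F1).

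In particular $\lambda_0\in M\langle S_0\rangle$ for a finite $S_0\subset S$. Enlarging $S_0$, we may assume that for some $k$ it contains $z_0,\dots,z_k$ but not $z_{k+1}$. By (\ref{rec}), $\lambda_{k+1}\in M\langle S_0\rangle$. By (\ref{claim}) and (F2), $v(z_{k+1})=-v(\lambda_{k+1})$ lies in the span of $v(M^\times)$ and $v(S_0)$. This contradicts the admissibility of $S$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemInt}]
By Tonelli's theorem and induction, we may assume that $x$ is one-dimensional. Fix $\ep>0$. We claim that there are finitely many definable functions $F_i(y,x)$ and $b_i(y)$ with the following property. Whenever $0<g(y,x)<\infty$ and $x\ne b_i(y)$ for all $i$, some $F_i(y,\cdot)$ is differentiable at $x$ and satisfies
\begin{equation}\label{prim}
e^{-\ep}\,\partial_xF_i(y,x)\le g(y,x)\le e^{\ep}\,\partial_xF_i(y,x).
\end{equation}

Suppose not. By the compactness theorem, some elementary extension contains $(y,x)$ with $0<g(y,x)<\infty$, such that $x$ is outside the definable closure $M$ of $\bbR\cup\{y\}$ and (\ref{prim}) fails for every definable function. Lemma \ref{lemAI} gives a definable $F$ with $\partial_xF(y,x)\asymp g(y,x)$. After multiplying $F$ by a real constant, the ratio is infinitely close to $1$. This contradiction proves the claim.

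Now take a cell decomposition such that, on each cell whose fibers are intervals, either $g=0$, or $g=\infty$, or (\ref{prim}) holds for one fixed $F_i$ that is $C^1$ in $x$. In the last case, the integral over a fiber is within the factor $e^{\pm\ep}$ of the increment of $F_i(y,\cdot)$ over that fiber. This increment is a definable function of $y$ with values in $[0,\infty]$. Summing over the cells completes the proof.
\end{proof}

\end{document}
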